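# Splitting of Riemannian and Totally Geodesic Foliations on Locally Symmetric Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A negatively curved locally symmetric space of finite volume has no nontrivial smooth Riemannian or totally geodesic foliation. In higher rank, products carry foliations of both kinds, and we ask whether there are others. We prove that every singular Riemannian foliation of a nonpositively curved locally symmetric space of finite volume is regular and parallel. The same holds for foliations defined by Riemannian submersions of class $C^{1,1}$. We also prove that every smooth totally geodesic foliation of a closed locally symmetric space of noncompact type is parallel. In particular, such a space has no smooth foliation by geodesics, whatever its rank. Both proofs begin by showing that transvections along the relevant geodesics preserve the foliation to infinite order. These infinitesimal symmetries are then made global, by analyticity in the first case and by a homological dimension count in the second.

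## 1 Introduction

### 1.1 Motivation

A foliation is *Riemannian* if its leaves are locally equidistant, and *totally geodesic* if its leaves are totally geodesic. Each condition singles out a distribution that geodesics cannot leave: the normal distribution in the first case and the tangent distribution in the second. Symmetric spaces of noncompact type have many such foliations, including those by horospheres and by asymptotic geodesics. The question is which of them descend to a quotient of finite volume.

In rank one, only the trivial foliations descend (Section 1.3). The geodesic flow is then uniformly hyperbolic, with the same exponents in every direction. In higher rank the exponents depend on the direction, and some of them vanish on the walls of the Weyl chambers. There are also genuine examples, since the factors of a product define foliations of both kinds.

A simple construction shows that the question is global. Let $Y$ be a closed hyperbolic surface with injectivity radius $\varrho$, and put
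$$
U=\{(p,p')\in Y\times Y:0<d(p,p')<\varrho\}. \tag{1.1}
$$
The curves $t\mapsto(c(t),c(t+s))$, where $c$ is a unit-speed geodesic of $Y$ and $0<s<\varrho$, are complete geodesics that foliate $U$. Thus an open set of finite volume can be foliated by complete geodesics without any splitting. One has to show that pieces of this kind never fit together to cover a closed manifold.

### 1.2 Main contributions

We call a foliation *parallel* if its tangent distribution is parallel. Its lift to the universal cover is then the foliation by one factor of a Riemannian product. Our results are the following.

- *Riemannian foliations.* On a nonpositively curved locally symmetric space of finite volume, every singular Riemannian foliation is regular and parallel (Theorem 3.1). No assumption is made on the rank, the lattice, the codimension or the closedness of the leaves.
- *Totally geodesic foliations.* On a closed locally symmetric space of noncompact type, every smooth totally geodesic foliation is parallel (Theorem 3.2). Finite volume suffices if the foliation is real analytic or its leaves have no Euclidean factor.
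- *Nonexistence.* In noncompact type, a space of finite volume has no continuous closed one-form of constant nonzero length, and a closed space has no smooth foliation by geodesics (Corollaries 3.3 and 3.4).

### 1.3 Related work

Ranjan (1986) excluded one-dimensional Riemannian foliations on closed manifolds of negative Ricci curvature. Riemannian foliations of compact hyperbolic and locally symmetric manifolds were studied by Kim and Walschap (1992) and Walschap (1993); see also Gromoll and Walschap (2009, Section 4.5).

The closest work is Zeghib's. He excluded Riemannian and $C^1$ totally geodesic foliations on closed negatively curved manifolds (Zeghib, 1995a). He also excluded Lipschitz totally geodesic foliations on negatively curved locally symmetric spaces of finite volume, and continuous geodesic foliations on closed hyperbolic three-manifolds (Zeghib, 1985, 1993, 1995b). The use of finite invariant volume to constrain Jacobi fields, which is our first step, comes from this literature. We know of no earlier proof of either of our theorems in rank at least two.

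On closed nonpositively curved manifolds, singular leaves were excluded by Töben (2007) for proper foliations with sections and by Lytchak (2009) in general. Quiroga-Barranco (2006) and Meigniez and Nozawa (2025) prove rigidity of Riemannian foliations whose *leaves* are locally symmetric. Here the symmetry assumption concerns only the ambient manifold.

Mu (2020) asserts that the mixed scalar curvature of a Riemannian foliation on a closed manifold has nonnegative integral, which would imply part of Theorem 3.1. That assertion fails for the torus fibration of a closed Sol manifold, where this curvature is the constant $-2$.

Three further ideas are borrowed. Obtaining infinitesimal Killing fields from an invariant measure goes back to Gromov (1988). Our proof of Borel density follows Furstenberg (1976). The nested local symmetry algebras of Section C resemble the F-structures of Cheeger and Gromov (1986).

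### 1.4 Organization

Section 2 gives the definitions. Section 3 states the theorems, derives their consequences and outlines the proofs. Section 4 shows why the hypotheses are needed, and Section 5 lists the cases left open. Full proofs are in the Supplementary Material, Sections A–C.

## 2 Geometric formulation

### 2.1 Notation

Let $X=X_0\times X_1\times\dots\times X_r$ be a simply connected symmetric space of dimension $n$, with $X_0$ Euclidean and $X_1,\dots,X_r$ irreducible of noncompact type. It has *noncompact type* if $X_0$ is a point. Throughout, $M=\Gamma\backslash X$ is a complete manifold of finite volume, and objects on $M$ are identified with their lifts to $X$.

Let $G$ be the group generated by the transvections of $X$. Its Lie algebra $\mathfrak g$ is the sum of the translation algebra of $X_0$ and one simple ideal for each $X_i$, $i\ge1$. Each $x\in X$ determines an involution $\theta$ and a decomposition $\mathfrak g=\mathfrak k_x\oplus\mathfrak p_x$. We identify $T_xX$ with $\mathfrak p_x$ and regard elements of $\mathfrak g$ as Killing fields.

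For $v\in\mathfrak p_x$, the geodesic with velocity $v$ is $\gamma_v(t)=\exp(tv)x$, and $\exp(tv)$ induces parallel transport along it. The operator $\operatorname{ad}v$ is diagonalizable over $\mathbb R$. In a parallel frame the Jacobi equation is
$$
J''=(\operatorname{ad}v)^2J. \tag{2.1}
$$
We write $\varphi_t$ for the geodesic flow. Smooth means $C^\infty$.

### 2.2 Distributions and foliations

**Definition 2.1 (Geodesic invariance).** A distribution $H$ is *geodesically invariant* if every geodesic tangent to $H$ at one time is tangent to $H$ at all times.

The tangent distribution of a totally geodesic foliation has this property. For any distribution $H$, put $V=H^\perp$ and let $P$ be the orthogonal projection onto $V$. Where $P$ is differentiable, define
$$
S_vu=P\nabla_u\bar v=-(\nabla_uP)v,\qquad v\in H_x,\ u\in V_x,
$$
where $\bar v$ is a section of $H$ extending $v$. If $V$ is tangent to a foliation, then $S_v$ is, up to sign, its shape operator, and is symmetric.

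**Definition 2.2 (Riemannian foliations).**

(a) A *singular Riemannian foliation* is a partition into connected immersed submanifolds with two properties. The smooth vector fields tangent to the leaves span every tangent space of every leaf, and a geodesic orthogonal to one leaf is orthogonal to all leaves that it meets. The foliation is *regular* if all leaves have the same dimension.

(b) A *$C^{1,1}$ Riemannian foliation* is a foliation defined locally by Riemannian submersions of class $C^{1,1}$ onto smooth Riemannian manifolds.

Class (b) includes foliations defined by local submetries onto smooth Riemannian manifolds, because such maps are $C^{1,1}$ Riemannian submersions (Berestovskii and Guijarro, 2000; Kapovitch and Lytchak, 2022, Theorem 1.2). The normal distribution in (b) is locally Lipschitz. It is geodesically invariant, since horizontal lifts of short geodesics minimize length.

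### 2.3 Infinitesimal symmetries

For a smooth distribution $H$, with $\mathcal L$ denoting the Lie derivative, put
$$
\mathfrak s_x=\{Z\in\mathfrak g:\mathcal L_ZP\text{ vanishes to infinite order at }x\},\qquad
\mathfrak f=\bigcap_{x\in X}\mathfrak s_x .
$$
Thus $\mathfrak s_x$ consists of the symmetries of the infinite jet of $H$ at $x$, and $\mathfrak f$ consists of the global symmetries of $H$ on $X$.

## 3 The splitting theorems

### 3.1 Statements

**Theorem 3.1 (Riemannian foliations).** Let $M$ be a complete locally symmetric space of nonpositive curvature and finite volume. Every singular Riemannian foliation of $M$ is regular and parallel. Every $C^{1,1}$ Riemannian foliation of $M$ is parallel.

**Theorem 3.2 (Totally geodesic foliations).** Let $M$ be a complete locally symmetric space of noncompact type and finite volume, and let $H$ be a smooth geodesically invariant distribution on $M$. Then $H$ is tangent to a totally geodesic foliation. Moreover, $H=\bigoplus_{i\in I}TX_i$ for some $I\subseteq\{1,\dots,r\}$ in each of the following cases:

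(a) $M$ is closed;

(b) $H$ is real analytic;

(c) the leaves have no local Euclidean factor.

Sections B and C contain the proofs.

### 3.2 Geometric consequences

**Corollary 3.3 (Submersions and the eikonal equation).** Let $M$ have noncompact type and finite volume. Then $M$ has no continuous closed one-form of constant nonzero length. If $X$ is irreducible, then $M$ has no singular Riemannian foliation other than those by points and by one leaf.

Indeed, a closed form of unit length is locally $df$ with $f\in C^1$ and $|\nabla f|=1$. Such an $f$ is a local submetry, as one sees by following integral curves of $\nabla f$. Theorem 3.1 would then give a parallel line field. But in noncompact type every parallel distribution is a sum of bundles $TX_i$, each of rank at least two. This description also gives the second assertion.

**Corollary 3.4 (No geodesic foliations).** A closed locally symmetric space of noncompact type has no smooth foliation by geodesics, and no smooth unit vector field $\xi$ with $\nabla_\xi\xi=0$.

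This is Theorem 3.2(a) for a distribution of rank one.

### 3.3 Outline of the proofs

The total space of a geodesically invariant distribution is invariant under $\varphi_t$. By (2.1), the Jacobian of $\varphi_t$ on this space is the norm of an exponential polynomial in $t$. Finite volume forces that exponential polynomial to be constant, so $H$ is integrable and the flow preserves volume (Proposition A.2).

A matrix of exponential polynomials with determinant one has an inverse of the same kind. It follows that every jet of $H$, read along one of its geodesics, is an exponential polynomial. Recurrence makes the jets constant, so $H_x\subseteq\mathfrak s_x$ (Proposition A.4).

If $H_x\subseteq\mathfrak f$ for every $x$, Borel density gives the splitting (Lemma A.5). For a Riemannian foliation, the volume identity says that the leaves are minimal. The defining submersions are then harmonic, hence analytic, and $\mathfrak s_x=\mathfrak f$.

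For a totally geodesic foliation, $\mathfrak s_x$ may jump, and the difficult case is that of flat leaves. We separate the weights of $H_x$ on $\mathfrak g$ into large and small ones wherever their norms have a gap. The part of $\mathfrak s_x$ with large weights generates a subalgebra that stays constant as long as the gap persists (Proposition C.2).

The regions on which gaps persist cover $X$. Where $m+1$ of them meet, their common stabilizer in $\Gamma$ has no mod $2$ homology in degrees $n-m$ and above (Lemma C.4). This forces $H_n(\Gamma;\mathbb Z/2)=0$, which is impossible for closed $M$.

## 4 Examples

**Example 4.1 (Volume and curvature).** Horospheres in hyperbolic space form a nonparallel Riemannian foliation, and their normal geodesics form a nonparallel totally geodesic foliation. The Hopf fibration of $S^3$ is of both kinds. Thus neither finite volume nor the sign of the curvature can be dropped.

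**Example 4.2 (Euclidean factors).** On the flat torus $\mathbb R^3/(2\pi\mathbb Z)^3$, the field $\cos z\,\partial_x+\sin z\,\partial_y$ is geodesic and not parallel. Theorem 3.2, unlike Theorem 3.1, therefore requires noncompact type.

**Example 4.3 (Vanishing exponents).** On $U\times U$, with $U$ as in (1.1), let $\xi_1,\xi_2$ be the two unit geodesic fields and $s_1,s_2$ the two distance functions. For every smooth function $\psi(s_1,s_2)$, the field $\cos\psi\,\xi_1+\sin\psi\,\xi_2$ is geodesic. Where $\psi$ vanishes on an open set, all isometries of the second factor become local symmetries. Hence $\mathfrak s_x$ does jump, and unique continuation is not available for smooth geodesic fields.

## 5 Discussion

For closed locally symmetric spaces of noncompact type, the smooth Riemannian foliations, the smooth totally geodesic foliations and the parallel foliations coincide. There are at most $2^r$ of them.

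One smooth case is not settled here: nonanalytic totally geodesic foliations with a flat factor on noncompact spaces of finite volume. Proposition C.2 still applies to them, but Lemma C.4 and the fundamental class both use compactness.

A second question concerns regularity. Proposition A.2 needs only a Lipschitz distribution, whereas Proposition A.4 uses all derivatives. We do not know whether Theorem 3.2(a) holds for Lipschitz distributions in higher rank.

---

# Supplementary Material

## A Volume and infinitesimal symmetries

### A.1 Exponential polynomials and volume

An *exponential polynomial* is a finite sum $f(t)=\sum_jp_j(t)e^{\lambda_jt}$, where the $\lambda_j$ are distinct real numbers and the $p_j$ are vector-valued polynomials. The class is closed under sums, products, derivatives and primitives, and it contains the solutions of (2.1).

**Lemma A.1.** If an exponential polynomial $f$ is not constant, then $|f(t)|\to\infty$ as $t\to+\infty$ or as $t\to-\infty$.

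*Proof.* If a positive exponent occurs, the largest one dominates at $+\infty$. If a negative exponent occurs, the smallest one dominates at $-\infty$. Otherwise $f$ is a nonconstant polynomial. ∎

Give the total space of a distribution $H$ the measure $\mu=d\mathrm{vol}(x)\,dv$. The set $W=\{v\in H:|v|\le1\}$ has finite measure. When $(\operatorname{ad}v)^2$ preserves $V_x$, let $E_v(t)\in\operatorname{End}V_x$ be the solution of (2.1) with $E_v(0)=I$ and $E_v'(0)=S_v$.

**Proposition A.2 (Constant Jacobian).** Let $H$ be a locally Lipschitz distribution of rank $q$ on an open set $M_0\subseteq M$. Suppose that, for each $v\in H$, the geodesic $\gamma_v$ lies in $M_0$ at almost every time and is tangent to $H$ whenever it lies in $M_0$. Then:

(i) a totally geodesic integral manifold of $H$ passes through every point of $M_0$;

(ii) for almost every $x\in M_0$ and every $v\in H_x$, $\det E_v(t)=1$ for all $t\in\mathbb R$, and in particular $\operatorname{tr}S_v=0$;

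(iii) if $M_0=M$, the flow $\varphi_t$ preserves $\mu$.

For smooth $H$, assertion (ii) holds at every point of $M_0$.

*Proof.* *The Jacobian.* Represent vectors tangent to $TM$ by initial data $(J,J')$ of Jacobi fields. Let $P$ be differentiable at $x$, and let $v\in H_x$. Choose orthonormal bases $(e_a)$ of $T_xM$ and $(h_i)$ of $H_x$. The vectors
$$
(e_a,-(\nabla_{e_a}P)v),\qquad(0,h_i) \tag{A.1}
$$
form a basis of $T_vH$ of unit $\mu$-volume. Their exterior product has a component in $\Lambda^nT_xM\otimes\Lambda^qT_xM$, equal to $\pm\mathrm{vol}\otimes\vec H_x$, where $\vec H_x=h_1\wedge\dots\wedge h_q$.

Apply $d\varphi_t$ to the basis (A.1), and let $w_v(t)$ be the same component of the exterior product, read in a parallel frame. By (2.1), $w_v$ is an exponential polynomial. If $P$ is also differentiable at $\gamma_v(t)\in M_0$, the images form a basis of $T_{\varphi_tv}H$. Hence
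$$
w_v(t)=\pm j_t(v)\,\mathrm{vol}\otimes\vec H_{\gamma_v(t)}, \tag{A.2}
$$
where $j_t$ is the Jacobian of $\varphi_t|_H$ with respect to $\mu$.

Put $W_t=\{v\in W:\gamma_v(t)\in M_0\}$. The map $\varphi_t:W_t\to W_{-t}$ is a locally bi-Lipschitz bijection. By Rademacher's theorem, (A.2) holds almost everywhere on $W_t$, and the area formula gives $\int_{W_t}|w_v(t)|\,d\mu\le\mu(W)$. Each $v\in W$ lies in $W_t$ for almost every $t$. Fubini's theorem and Fatou's lemma therefore give
$$
\int_W\liminf_{T\to\infty}\frac1{2T}\int_{-T}^T|w_v(t)|\,dt\,d\mu(v)\le\mu(W)<\infty .
$$
By Lemma A.1, $w_v$ is constant for almost every $v\in W$, and by scaling for almost every $v\in H$. This proves (iii).

For almost every $v$, (A.2) holds at almost every $t$, so $H_{\gamma_v(t)}$ is the parallel transport of $H_x$ at those times. By continuity, $P$ is parallel along every geodesic tangent to $H$, wherever it is defined.

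*Integral manifolds.* Take a short $v\in H_x$ and any $h\in H_x$. Let $J$ be the Jacobi field of the variation $\gamma_{v+sh}$, so that $J(0)=0$.

For fixed $t$, the curve $s\mapsto\gamma_{v+sh}(t)$ stays within distance $|s||PJ(t)|+o(s)$ of the geodesic with velocity $J(t)-PJ(t)\in H$. Along that geodesic $P$ is parallel. Taking difference quotients in $P\dot\gamma_{v+sh}(t)=0$ thus gives
$$
|PJ'|\le L|v|\,|PJ|,
$$
where $L$ is a local Lipschitz constant of $P$. Since $(PJ)'=PJ'$, Gronwall's inequality gives $PJ=0$.

The exponential image of a small ball in $H_x$ is therefore an integral manifold. The derivative of $P$ vanishes in all directions of $H$, so its second fundamental form is zero. This proves (i). In particular, $H_x$ is a Lie triple system, and $(\operatorname{ad}v)^2$ preserves $H_x$ and $V_x$.

*The determinant.* With an orthonormal basis $(u_b)$ of $V_x$, the basis (A.1) may now be taken to be $(h_i,0)$, $(0,h_i)$, $(u_b,S_vu_b)$. The first $2q$ vectors evolve in $H_x\oplus H_x$ with determinant one, and the others evolve in $V_x\oplus V_x$. Hence $|w_v(t)|=|\det E_v(t)|$.

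Assertion (ii) follows for almost every $v$. Continuity in $v$ gives it for all $v$ over almost every $x$, and continuity in $x$ gives the smooth case. ∎

### A.2 Transvections preserve jets

For the rest of Section A, $H$ is a smooth geodesically invariant distribution on $M$.

**Lemma A.3.** Each $\mathfrak s_x$ is a Lie subalgebra. If $x_s$ and $Z_s\in\mathfrak s_{x_s}$ depend smoothly on $s$, then $\dot Z_s\in\mathfrak s_{x_s}$.

*Proof.* Lie differentiation preserves vanishing to infinite order at $x$, which gives the first assertion. For the second, differentiate $\nabla^j(\mathcal L_{Z_s}P)(x_s)=0$ in $s$. The term caused by the motion of $x_s$ involves $\nabla^{j+1}(\mathcal L_{Z_s}P)(x_s)$ and vanishes. ∎

**Proposition A.4 (Stationary jets).** For every $x\in X$, $H_x\subseteq\mathfrak s_x$.

*Proof.* Fix $v\in H_x$, and let $P^t$ be the pullback of $P$ by $\exp(tv)$. We first show that the Taylor coefficients of $P^t$ at $x$ are exponential polynomials in $t$.

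*A parametrization of $P^t$.* Let $A$ be the nonnegative square root of $(\operatorname{ad}v)^2$ on $H_x$. Choose a local section $\bar v$ of $H$ with $\bar v(x)=v$ and
$$
\nabla_h\bar v=Ah\quad(h\in H_x),\qquad\nabla_u\bar v=S_vu\quad(u\in V_x).
$$
This is possible because the $H$-component of $\nabla\bar v$ can be prescribed freely, and the leaves are totally geodesic. Regard $\bar v(y)$ as an element of $\mathfrak p_y\subseteq\mathfrak g$, and put
$$
g_t(y)=\exp(-tv)\exp(t\bar v(y)),\qquad F_t(y)=g_t(y)y .
$$
Since $P$ is parallel along the geodesic with velocity $\bar v(y)$,
$$
P^t_{F_t(y)}=g_t(y)_*\,P_y\,g_t(y)_*^{-1}. \tag{A.3}
$$

*Taylor coefficients.* Embed $G$ in a matrix group, using the adjoint representation on the simple factors and unipotent matrices for translations. Then $v$ has real spectrum. Each Taylor coefficient of $y\mapsto\exp(t\bar v(y))$ at $x$ solves a linear equation $\dot R=vR+b(t)$, where $b$ is a linear combination of coefficients of lower order. By induction these coefficients are exponential polynomials, and so are those of $g_t$.

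Now $g_t(x)$ is the identity for all $t$. The Taylor coefficients of $F_t$, and of the right side of (A.3), are therefore fixed polynomials in those of $g_t$.

The map $F_t$ fixes $x$, and (2.1) gives $dF_t(x)=e^{tA}\oplus E_v(t)$. Since $\det E_v=1$, Cramer's rule shows that $dF_t(x)^{-1}$ is an exponential polynomial. The Taylor coefficients of $F_t^{-1}$ are polynomials in those of $F_t$ and the entries of $dF_t(x)^{-1}$. Composing (A.3) with $F_t^{-1}$ proves the claim.

*Recurrence.* For each $j$, the tensor $\nabla^jP^t(x)$ is thus an exponential polynomial. Its norm equals $|\nabla^jP|(\gamma_v(t))$. By Proposition A.2(iii) and Poincaré recurrence, for almost every $v$ the geodesic returns to a compact subset of $M$ at arbitrarily large positive and negative times.

For these $v$, Lemma A.1 makes $\nabla^jP^t(x)$ constant. Its derivative at $t=0$ is $\nabla^j(\mathcal L_vP)(x)$, which therefore vanishes. Continuity extends this to all $v\in H$. ∎

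### A.3 Global symmetries force a splitting

**Lemma A.5.** Suppose that $H_x\subseteq\mathfrak f$ for every $x$. Then $H=H^0\oplus\bigoplus_{i\in I}TX_i$ for some distribution $H^0\subseteq TX_0$ and some $I\subseteq\{1,\dots,r\}$.

*Proof.* The subalgebra $\mathfrak f$ is $\operatorname{Ad}\Gamma$-invariant. Hence $\Phi(\Gamma g)=\operatorname{Ad}(g^{-1})\mathfrak f$ defines a continuous map from $\Gamma\backslash\operatorname{Isom}X$ to a Grassmannian. Its domain has a finite right-invariant measure.

Fix $o\in X$ and $v\in\mathfrak p_o$. Then $\Phi(\Gamma g\exp tv)=e^{-t\operatorname{ad}v}\Phi(\Gamma g)$. As $t\to\infty$, this converges to an $\operatorname{ad}v$-invariant subspace, because $\operatorname{ad}v$ is diagonalizable over $\mathbb R$. At a recurrent point the limit equals $\Phi(\Gamma g)$. Recurrent points are dense, so $[v,\mathfrak f]\subseteq\mathfrak f$. Since $\mathfrak p_o$ generates $\mathfrak g$, the subalgebra $\mathfrak f$ is an ideal.

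Suppose that a vector of $H_x$ has a nonzero component in $TX_i$, where $i\ge1$. Then $\mathfrak f$ contains the $i$th simple ideal, so the isotropy algebra of $X_i$ preserves $H_x$. That algebra acts irreducibly and nontrivially on the tangent space of $X_i$, and trivially on the other factors. Hence $H_x$ contains the whole tangent space of $X_i$.

For each $i$, the set of points where this happens is both open and closed. The lemma follows. ∎

## B Proof of Theorem 3.1

For a singular Riemannian foliation, let $M_0$ be the union of the leaves of maximal dimension. This set is open and dense (Molino, 1988, Chapter 6). A geodesic orthogonal to a leaf of $M_0$ lies in $M_0$ outside a discrete set of times (Lytchak and Thorbergsson, 2010, Section 4). For a $C^{1,1}$ Riemannian foliation, put $M_0=M$. In both cases, Proposition A.2 applies to the normal distribution $H$ on $M_0$.

*No singular leaves.* Suppose that $Q$ is a small open piece of a leaf of dimension less than $\operatorname{rank}V$. Let $p$ be the foot-point projection of a thin tube onto $Q$, and choose $x\in M_0$ in the tube.

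Geodesics normal to $Q$ are orthogonal to all leaves. Hence $\bar v(y)=\exp_y^{-1}p(y)$ is a smooth section of $H$ near $x$. Put $v=\bar v(x)$.

For $u\in V_x$, let $J$ be the Jacobi field obtained by varying $y$ in the direction $u$ in the family $\exp_y(t\bar v(y))$. In a parallel frame, its $V_x$-component is $E_v(t)u$. Also $J(1)=dp(u)$. Thus $\operatorname{rank}E_v(1)\le\dim Q<\dim V_x$, contradicting $\det E_v(1)=1$. Hence $M_0=M$.

*Analyticity.* Let $\pi$ be a Riemannian submersion defining the foliation near $x$, and let $\Sigma$ be the totally geodesic integral manifold of $H$ through $x$. The restriction $\pi|_\Sigma$ is a local isometry. We may therefore take the real-analytic manifold $\Sigma$ as the base of $\pi$.

Horizontal geodesics project to geodesics, so $\nabla d\pi(h,h)=0$ for $h\in H$. The trace of $\nabla d\pi$ over $V$ is, up to sign, the projected mean curvature vector of the leaves. It vanishes almost everywhere because $\operatorname{tr}S_v=0$. In coordinates on $\Sigma$, with Christoffel symbols $c^a_{bc}$, we obtain
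$$
\Delta\pi^a=-\sum_{b,c}c^a_{bc}(\pi)\langle\nabla\pi^b,\nabla\pi^c\rangle
$$
almost everywhere.

Since $\pi\in C^{1,1}$, Schauder theory makes $\pi$ smooth. Smooth solutions of analytic elliptic systems are analytic (Morrey, 1958). Hence $P$ is real analytic, and $\mathfrak s_x=\mathfrak f$ for every $x$.

*Splitting.* Proposition A.4 and Lemma A.5 give $H=H^0\oplus\bigoplus_{i\in I}TX_i$. If $v\in TX_i\subseteq H$, then $S_v=0$ because $TX_i$ is parallel. If $v\in H^0$, then $\operatorname{ad}v=0$, so $\det(I+tS_v)=1$ for all $t$. As $S_v$ is symmetric, it is zero.

Thus $S_v=0$ for all $v\in H$. Together with Proposition A.2(i), this shows that $H$ is parallel. ∎

## C Proof of Theorem 3.2

In this section $X$ has noncompact type, $B$ is the Killing form of $\mathfrak g$, and $H$ is smooth and geodesically invariant. Proposition A.2(i) gives integrability. If $H$ is analytic, then $\mathfrak s_x=\mathfrak f$, so Proposition A.4 and Lemma A.5 prove case (b). It remains to treat cases (a) and (c).

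### C.1 Symmetries with large weights

Let $\mathfrak a\subseteq H_x$ be a nonzero abelian subspace with orthonormal basis $(e_i)$. Write $\mathfrak g=\bigoplus\mathfrak g_\lambda$ for the weight decomposition under $\mathfrak a$. Then $\theta\mathfrak g_\lambda=\mathfrak g_{-\lambda}$, and
$$
C=\sum_i(\operatorname{ad}e_i)^2
$$
acts on $\mathfrak g_\lambda$ by $|\lambda|^2$. List the norms of the weights, with multiplicity, as $\nu_1\ge\dots\ge\nu_{\dim\mathfrak g}=0$.

We call $d$ a *gap index* if $\nu_d>2\nu_{d+1}$. Given such an index, call a weight *large* if $|\lambda|\ge\nu_d$ and *small* otherwise. Let $\mathfrak b$ and $\mathfrak z$ be the sums of the large and small weight spaces. Both are $\theta$-stable, and the triangle inequality gives
$$
[\mathfrak z,\mathfrak z]\subseteq\mathfrak z,\qquad[\mathfrak z,\mathfrak b]\subseteq\mathfrak b. \tag{C.1}
$$

Let $\Pi$ be the projection onto $\mathfrak b$ along $\mathfrak z$. Both $\Pi$ and $C^{-1}\Pi$ are polynomials in $C$. They commute with $\theta$, and they preserve $\mathfrak s_x$ by Proposition A.4. Define
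$$
\mathfrak u=\mathfrak s_x\cap\mathfrak b,\qquad\mathfrak m=\text{the Lie subalgebra generated by }\mathfrak u .
$$
We also put $\mathfrak l=H_x+[H_x,H_x]$, which is a $\theta$-stable subalgebra of $\mathfrak s_x$.

**Lemma C.1.** Projection onto $\mathfrak p_x$ maps $\mathfrak u$ onto $\mathfrak b\cap\mathfrak p_x$, with kernel $\mathfrak b\cap[H_x,H_x]$. Moreover,
$$
\mathfrak u=\{Z\in\mathfrak b:(\mathcal L_ZP)(x)=0\},\qquad\dim\mathfrak u=d/2+\dim(\mathfrak b\cap H_x). \tag{C.2}
$$

*Proof.* Fix $e\in\mathfrak p_x$. Extend each $e_i$ to a smooth section $e_i(s)$ of $H$ along $\exp(se)x$. Write $e_i(s)=\operatorname{Ad}(\exp se)w_i(s)$ with $w_i(s)\in\mathfrak p_x$. By Lemma A.3, the derivative $\dot e_i=[e,e_i]+\dot w_i$ at $s=0$ lies in $\mathfrak s_x$. Hence
$$
\sum_i[e_i,\dot e_i]=-Ce+\sum_i[e_i,\dot w_i]\in\mathfrak s_x .
$$
The last sum lies in $\mathfrak k_x$. Applying $-C^{-1}\Pi$ gives an element of $\mathfrak u$ with $\mathfrak p_x$-component $\Pi e$. This proves surjectivity.

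Now let $Z\in\mathfrak b\cap\mathfrak k_x$ satisfy $(\mathcal L_ZP)(x)=0$. Then $\operatorname{ad}Z$ preserves $H_x$, so $CZ\in[H_x,H_x]$. Since $C$ preserves $[H_x,H_x]$, we get $Z=C^{-1}\Pi CZ\in[H_x,H_x]\subseteq\mathfrak s_x$. This identifies the kernel. Together with surjectivity, it proves the first identity in (C.2).

On both $\mathfrak b$ and $\mathfrak b\cap\mathfrak l$, the involution $\theta$ exchanges opposite nonzero weights. Its two eigenspaces therefore have equal dimensions. This gives the dimension formula. ∎

### C.2 Persistence of the generated algebra

**Proposition C.2.** Let $x_s$, $0\le s\le1$, be a smooth path. Let $\mathfrak a_s\subseteq H_{x_s}$ be a smooth family of nonzero abelian subspaces with a common gap index $d$. Then $\mathfrak m_s$ does not depend on $s$.

*Proof.* The gap makes $\Pi_s$ smooth in $s$. Its restriction to $H_{x_s}$ is a projection, so it has constant rank. By (C.2), $\mathfrak u_s$ is the kernel of a smooth family of linear maps of constant rank. Hence $\mathfrak u_s$ is a smooth family of subspaces.

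*Motion of the large weight spaces.* Choose a smooth orthonormal basis $e_i(s)$ of $\mathfrak a_s$. By Lemma A.3, $\dot e_i\in\mathfrak s_{x_s}$. Therefore
$$
\xi_s=-C^{-1}\Pi\sum_j[e_j,\dot e_j]
$$
lies in $\mathfrak u_s$. Differentiating $[e_i,e_j]=0$ gives $[e_i,\dot e_j]=[e_j,\dot e_i]$. Since the operators $\operatorname{ad}e_i$ commute,
$$
[\xi,e_i]=C^{-1}\Pi\sum_j[e_j,[e_j,\dot e_i]]=\Pi\dot e_i .
$$

Thus $\dot e_i-[\xi,e_i]\in\mathfrak z$. By (C.1), it follows that $\dot C=[\operatorname{ad}\xi,C]+T$, where $T$ commutes with $\Pi$.

Differentiating $[C,\Pi]=0$ now shows that $\dot\Pi-[\operatorname{ad}\xi,\Pi]$ commutes with $C$. This operator maps $\mathfrak b$ into $\mathfrak z$ and $\mathfrak z$ into $\mathfrak b$, and $C$ has disjoint spectra on these two spaces. Hence
$$
\dot\Pi=[\operatorname{ad}\xi,\Pi]. \tag{C.3}
$$

*Motion of $\mathfrak u_s$.* Let $Z_s$ be a smooth section of $\mathfrak u_s$. By Lemma A.3, $\dot Z-[\xi,Z]$ lies in $\mathfrak s_{x_s}$. Differentiating $Z=\Pi Z$ and using (C.3) shows that it also lies in $\mathfrak b_s$. So it lies in $\mathfrak u_s$.

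Solve $\dot g_s=\xi_sg_s$ in $G$, with $g_0$ the identity. The preceding paragraph shows that $\operatorname{Ad}(g_s^{-1})\mathfrak u_s=\mathfrak u_0$. In particular,
$$
g_s^{-1}\dot g_s=\operatorname{Ad}(g_s^{-1})\xi_s\in\mathfrak u_0 .
$$
Hence $g_s$ lies in the connected subgroup with Lie algebra $\mathfrak m_0$, and $\mathfrak m_s=\operatorname{Ad}(g_s)\mathfrak m_0=\mathfrak m_0$. ∎

### C.3 Leaves without a Euclidean factor

The algebra $\mathfrak g$ has finitely many $G$-conjugacy classes of semisimple subalgebras (Richardson, 1967). Two conjugate $\theta$-stable subalgebras are conjugate under the isotropy group. To see this, the polar decomposition reduces us to the case $\mathfrak l'=\operatorname{Ad}(\exp Z)\mathfrak l$ with $Z\in\mathfrak p_x$. Applying $\theta$ shows that $\operatorname{Ad}(\exp2Z)$ preserves $\mathfrak l$. So does its positive square root, and $\mathfrak l'=\mathfrak l$.

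Consequently, the pairs consisting of a point and a Lie triple system without Euclidean factor at that point form finitely many $G$-orbits. Each orbit is a closed submanifold of a Grassmann bundle of $X$.

*Proof of Theorem 3.2(c).* By connectedness, all pairs $(x,H_x)$ lie in one orbit. Given a smooth path $x_s$, choose a smooth path $k_s$ in $G$ carrying $(x_0,H_{x_0})$ to $(x_s,H_{x_s})$.

For $0\ne v\in H_{x_0}$, take $\mathfrak a_s=\mathbb R\operatorname{Ad}(k_s)v$, and let $d$ be the rank of $\operatorname{ad}v$. This is a gap index for every $s$. By Proposition C.2, the associated algebra $\mathfrak m_s$ is constant.

Let $\mathfrak M_x\subseteq\mathfrak s_x$ be generated by the algebras $\mathfrak m$ obtained in this way from all nonzero $v\in H_x$. Then $\mathfrak M_x$ is independent of $x$, so it lies in $\mathfrak f$.

The space $\mathfrak u$ associated with $v$ contains $[v,\mathfrak l]$. Hence $\mathfrak M_x$ contains $[H_x,[H_x,H_x]]$, which equals $H_x$ because there is no Euclidean factor. Lemma A.5 completes the proof. ∎

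For a general $H$, write $H_x=H'_x\oplus H''_x$, where $H''_x$ is the Euclidean factor. It is the kernel of the Ricci operator of the leaf. By the finiteness above, the nonzero eigenvalues of this operator belong to a fixed finite set. Its rank is therefore constant, and $H'$ and $H''$ are smooth distributions.

Both are geodesically invariant, because they are tangent to de Rham factors of the leaves. Case (c) applies to $H'$. To prove case (a), it suffices to show that a closed $M$ has no nonzero smooth geodesically invariant distribution with flat leaves.

### C.4 Flat leaves and homological dimension

Suppose from now on that $M$ is closed and that $H\ne0$ has flat leaves. Passing to a finite cover, assume $\Gamma\subseteq G$. At each point take $\mathfrak a=H_x$. Fix a gap index at $x$, and let $\mathfrak n$ be the normalizer of $\mathfrak m$. It contains $\mathfrak a$.

**Lemma C.3.** For every large weight $\lambda$, the space $\mathfrak g_\lambda+\mathfrak g_{-\lambda}$ is not contained in $\mathfrak n$.

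*Proof.* Here $[H_x,H_x]=0$. By Lemma C.1, $\mathfrak u$ projects isomorphically onto $\mathfrak b\cap\mathfrak p_x$. Since $\mathfrak u$ is $\mathfrak a$-invariant, we may replace $\lambda$ by $-\lambda$ if necessary and choose $0\ne Z\in\mathfrak u\cap\mathfrak g_\lambda$.

Suppose that $\theta Z\in\mathfrak n$. Then $h=[\theta Z,Z]$ lies in $\mathfrak m\cap\mathfrak p_x$ and has weight zero. For $a\in\mathfrak a$,
$$
B(h,a)=-\lambda(a)B(\theta Z,Z).
$$
Hence $h\ne0$.

Both $[h,Z]$ and $\theta[h,Z]=-[h,\theta Z]$ lie in $\mathfrak m\cap\mathfrak b=\mathfrak u$. Their sum lies in $\mathfrak u\cap\mathfrak k_x=0$, and their weights differ. So $[h,Z]=0$. This gives $B(h,h)=-B([h,Z],\theta Z)=0$, contradicting the positivity of $B$ on $\mathfrak p_x$. ∎

The next lemma uses three facts about real linear algebraic groups. Reductive means that the unipotent radical is trivial.

1. In a reductive group, a finite tuple has a closed orbit under simultaneous conjugation exactly when it generates a subgroup with reductive Zariski closure (Richardson, 1988, Section 11).
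2. Every reductive subgroup of an algebraic group lies in a maximal reductive subgroup, and the maximal ones are conjugate (Mostow, 1956).
3. A reductive algebraic subgroup of $\operatorname{Aut}\mathfrak g$ is stable under some Cartan involution (Mostow, 1955).

**Lemma C.4 (Dimension of stabilizers).** Suppose that the large weights have at least $m+1$ distinct norms. If $\Lambda\subseteq\Gamma$ normalizes $\mathfrak m$, then $H_j(\Lambda;\mathbb Z/2)=0$ for all $j\ge n-m$.

*Proof.* Homology commutes with direct limits, so assume that $\Lambda$ is generated by a finite tuple. Its $\Gamma$-conjugates form a closed discrete set. Since $G/\Gamma$ is compact, its $G$-orbit is closed. The group $G$ has finite index in $\operatorname{Aut}\mathfrak g$, so fact 1 shows that the Zariski closure of $\Lambda$ is reductive.

In the algebraic group of automorphisms preserving $\mathfrak m$, choose a maximal reductive subgroup $L$ containing $\exp\mathfrak a$. Its Lie algebra $\mathfrak r$ satisfies $\mathfrak a\subseteq\mathfrak r\subseteq\mathfrak n$. By fact 2, $\Lambda$ is conjugate into $L$.

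By fact 3, $L$ is stable under a Cartan involution, with decomposition $\mathfrak g=\mathfrak k'\oplus\mathfrak p'$. The quotient of $L$ by a maximal compact subgroup is diffeomorphic to $\mathfrak r\cap\mathfrak p'$. The discrete torsion-free group $\Lambda$ acts freely and properly on this contractible manifold. It remains to show that its dimension is at most $n-m-1$.

Let $\mathfrak r^\perp$ be the complement of $\mathfrak r$ with respect to $B$. The codimension of $\mathfrak r\cap\mathfrak p'$ in $\mathfrak p'$ is the positive index of $B$ on $\mathfrak r^\perp$. This complement is $\mathfrak a$-invariant.

By Lemma C.3, $\mathfrak r^\perp\cap(\mathfrak g_\lambda+\mathfrak g_{-\lambda})\ne0$ for each large $\lambda$. On this subspace $B$ pairs the two weights nondegenerately, so it has a positive direction. Weights of different norms give mutually orthogonal subspaces. The positive index is therefore at least $m+1$. ∎

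### C.5 Completion of the proof

*The cover.* For $1\le d<\dim\mathfrak g$, put
$$
O_d=\{x\in X:\nu_d(x)>2\nu_{d+1}(x)\}.
$$
These sets are open and $\Gamma$-invariant. They cover $X$, because the number of nonzero weights at $x$ is a gap index. By Proposition C.2, the algebra $\mathfrak m$ with index $d$ is constant on each component of $O_d$. The stabilizer of that component in $\Gamma$ therefore normalizes it.

Let $\mathcal K$ be the nerve of the cover by all components of all the sets $O_d$, each labelled by its index. Components with the same label are disjoint. An $m$-simplex $\sigma$ thus has labels $d_0<\dots<d_m$, and its stabilizer $\Gamma_\sigma$ fixes every vertex.

At a point common to these components, $\nu_{d_0}>\dots>\nu_{d_m}>0$. All of these are norms of large weights for the index $d_m$. Lemma C.4 gives
$$
H_j(\Gamma_\sigma;\mathbb Z/2)=0\qquad(j\ge n-m). \tag{C.4}
$$

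*The fundamental class.* Use coefficients in $\mathbb Z/2$. The equivariant homology spectral sequence (Brown, 1982, Section VII.7) has the form
$$
E^1_{m,j}=\bigoplus_\sigma H_j(\Gamma_\sigma)\ \Longrightarrow\ H^\Gamma_{m+j}(\mathcal K),
$$
where $\sigma$ runs over representatives of the orbits of $m$-simplices. By (C.4), $H_n^\Gamma(\mathcal K)=0$.

A partition of unity on $M$ subordinate to the sets $\Gamma\backslash O_d$ defines an equivariant map $X\to\mathcal K$. Since $X$ is contractible, the composition
$$
H_n^\Gamma(X)\longrightarrow H_n^\Gamma(\mathcal K)\longrightarrow H_n^\Gamma(\mathrm{point})=H_n(\Gamma)
$$
is an isomorphism. Hence $H_n(M;\mathbb Z/2)=0$, which is false for a closed $n$-manifold. This excludes flat leaves and proves Theorem 3.2(a). ∎
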